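\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand\cA{\mathcal{A}}
\newcommand\cL{\mathcal{L}}
\newcommand\cV{\mathcal{V}}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\ee{\mathbf{e}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Level structures in bounded degree]{Level structures on abelian varieties\\ over number fields of bounded degree}
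\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$. By a \defi{full level}-$m$ structure on $A$ we mean an isomorphism of $K$-group schemes
\[
A[m]\,\xrightarrow{\ \sim\ }\,(\ZZ/m\ZZ)^g\times(\mu_m)^g .
\]
{\sc Abramovich} and {\sc V\'arilly-Alvarado} \cite{AVAVojta} deduced from {\sc Vojta}'s conjecture that, for principally polarized $A$, the level $m$ is at most an unspecified constant depending on $K$ and $g$. We show that, up to finitely many exceptions, the level is less than $160\,[K:\QQ]$, whatever the dimension. The exceptions remain finite in number when $K$ ranges over all fields of a given degree. Moreover, we only assume {\sc Lang}'s conjecture (Conjecture~\ref{conj:Lang} below), which is a consequence of {\sc Vojta}'s.

\begin{thmintro}\label{thm:A}
Let $g$ and $d$ be positive integers, and assume {\sc Lang}'s conjecture. Consider all abelian varieties $A$ of dimension $g$, over all number fields of degree at most $d$, that have a full level-$m$ structure with
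\[
m\geq 160\,d .
\]
Then only finitely many levels $m$ occur, and the varieties $A$ fall into finitely many isomorphism classes over $\overline{\QQ}$.
\end{thmintro}

The main ingredient is an unconditional statement about the moduli space $\cA_g^{[m]}$ of principally polarized abelian varieties with full level-$m$ structure.

\begin{thmintro}\label{thm:B}
Let $g$ and $d$ be positive integers, and let $m\geq 160\,d$. Then every irreducible complex subvariety of positive dimension in the symmetric power $\Sym^d\cA_g^{[m]}$ is of general type.
\end{thmintro}

\tableofcontents

\section{Introduction}

\subsection{{\textsc{Lang}}'s conjecture and level structures}

Our only unproved hypothesis is the following.

\begin{conjecture}[{\sc Lang}]\label{conj:Lang}
If $X$ is a positive-dimensional variety of general type over a number field $K$, then $X(K)$ is not Zariski-dense in $X$.
\end{conjecture}

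It was used in \cite{AVALang} to bound levels that are powers of a fixed prime. {\sc Turcas} \cite{Turcas} recently derived from it a positive answer to {\sc Serre}'s uniformity question. He also reports that {\sc Alp\"oge} has announced a proof of the conjectures of {\sc Vojta} and {\sc Lang}; we make no use of that announcement.

The geometric study of high level structures goes back to {\sc Nadel} \cite{Nadel} and {\sc Hwang--To} \cite{HT}. The closest precedent for Theorem~\ref{thm:B} is due to {\sc Brunebarbe}, who proved the case $d=1$ for $m>12g$ in \cite{Bru1} and for $m>6g$ in \cite[Theorem~7.1]{Bru2}. Hyperbolicity of symmetric powers was studied by {\sc Cadorel, Campana} and {\sc Rousseau} \cite{CCR}. Over complex function fields, {\sc Looper--Yap} \cite{LY} and {\sc Gao--Gu} \cite{GG} bound the entire torsion subgroup of a traceless abelian variety in terms of $g$ and the gonality. {\sc Gao} and {\sc Gu} also treat semistable abelian varieties over number fields, under a conjecture of {\sc Szpiro} type. The bounds on the level in these works all depend on $g$.

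The threshold in Theorem~\ref{thm:A} has to grow with $d$. Indeed, any elliptic curve $E/\QQ$, and with it $E^g$, acquires a full level-$m$ structure over a field of degree at most $\#\mathrm{SL}_2(\ZZ/m\ZZ)\leq m^3$. So for every $g$ the true threshold lies between $d^{1/3}$ and $160\,d$. We have not been able to close this gap. Our argument also gives no effective control of the finitely many exceptions.

\subsection{Ramification and collisions}

A subvariety $X$ of $\Sym^d\cA_g^{[m]}$ has a branched cover of degree at most $d$ that carries a family $A$ of abelian varieties. If $X$ is not of general type, it contains curves on which $\Omega_X$ has almost no positivity. Over such a curve, {\sc Zuo}'s negativity theorem essentially bounds the height of $A$ by the number of poles of the Kodaira--Spencer map, counted with their ranks. We show that this number is at most $156\,d/m$ times the height.

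Poles come from degenerate fibers and from ramification. At a ramification point, two conjugates $A$ and $A'$ of the family collide together with their level structures. A collision can produce a pole of any rank up to $g$, so a count of collisions alone would lose a factor of $g$. We therefore count each collision with the appropriate rank (Proposition~\ref{prop:collisions}). To do so, we divide $A\times A'$ by the graph of the level structures and pass to a canonical abelian subfamily $P$. All quotients of a very general fiber of $P$ have small volume, whereas at a collision the fiber acquires a quotient of large volume.

\subsection{Theta functions and singularities of divisors}

Proposition~\ref{prop:height} bounds the total size of such jumps in terms of the height. Its proof follows the usual pattern of transcendence theory: construct an auxiliary section, apply a zero estimate, and examine the first nonzero jet. It is close in outline to the method of \cite{GG}, and its purely toric case is a weak form of the height bounds of {\sc de Jong--Shokrieh} \cite{dJS}. The point here is that the constants do not involve the dimension. For this we replace the classical zero estimates by a bound on log canonical thresholds. That bound is proved in the Appendix by combining subadjunction with generic vanishing, in the spirit of {\sc Ein--Lazarsfeld} \cite{EL} and {\sc Jiang} \cite{Jiang}.

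Theorem~\ref{thm:B} gives Theorem~\ref{thm:A} one level at a time. To exclude very large levels we adapt the strategy that {\sc Turcas} \cite{Turcas} applies to elliptic curves: we produce too many principally polarized varieties isogenous to $A^2$.

\section{Preliminaries}
\addtocontents{toc}{\protect\noindent\hspace{0.26in}Slopes, heights, period matrices, and test curves.\protect\par}

We work over $\CC$ until \S\ref{ss:bounding}. We write $M[x]=x^tMx$ for a symmetric matrix $M$, and $\ee(u)=\exp(2\pi iu)$; the letter $e$ always denotes $\exp(1)$. The largest Harder--Narasimhan slope of a vector bundle on a curve is denoted $\mu_{\max}$. We use freely that tensor products, symmetric powers and finite pullbacks of semistable bundles are semistable.

\subsection{Slopes of abelian varieties}

A \defi{$\QQ$-polarization} on an abelian variety $P$ of dimension $n$ is an ample class $L\in \mathrm{NS}(P)_\QQ$. It defines a Hermitian metric on $\Lie P$, whose imaginary part is a rational symplectic form $\langle\ ,\ \rangle$ on the period lattice. The covolume of this lattice is $\chi(P)=\chi(L)=L^n/n!$; we set $\chi(0)=1$. Abelian subvarieties of $P$, and varieties isogenous to $P$, are always given the metric induced from $\Lie P$. For $n>0$ define the \defi{slope}
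\[
\sigma(P)=\sup_{P'\subsetneq P}\left(\frac{\chi(P)}{\chi(P')}\right)^{1/(n-\dim P')},
\]
where $P'$ runs over the proper abelian subvarieties, including $0$. If $L$ is principal then $\sigma(P)\leq1$.

\begin{lemma}\label{lem:zero}
Give linear coordinates $z_1,\dots,z_n$ on $\Lie P$ positive rational weights $w_1,\dots,w_n$. Let $s$ be a nonzero section of a line bundle of class $NL$, and let $w(s)$ be the least weight of a monomial in its Taylor expansion at the origin. Then
\[
w(s)\leq 2\sigma(P)\,N\,(w_1+\dots+w_n).
\]
\end{lemma}

\begin{proof}
The log canonical threshold of the divisor of $s$ is at most $(\sum w_i)/w(s)$ by \cite[Proposition~8.13]{KolPairs}. It is at least $1/(2N\sigma(P))$ by Proposition~\ref{prop:lct}.
\end{proof}

\subsection{Families over curves}\label{ss:families}

Let $C$ be a smooth connected projective curve. A \defi{family} over $C$ is a $\QQ$-polarized abelian scheme $P$ over a dense open subset, with unipotent local monodromy. Let $\omega_P$ be the Hodge bundle of its semi-abelian extension, and let $h(P)=\deg\omega_P$ be its \defi{height}. We write $\sigma(P)$ for the slope of a very general fiber.

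The bundle $\omega_P$ is nef, and any subsheaf of $\omega_P$ killed by the Kodaira--Spencer map has degree at most $0$; both facts are contained in \cite[Theorem~1.2]{Zuo}. The height is invariant under isogeny and additive in products, so a subfamily of $P$ has height at most $h(P)$. A finite base change multiplies the height by its degree.

A \defi{family of level $m$}, for $m\geq3$, is a principally polarized family with a full level-$m$ structure. In this case the monodromy is automatically unipotent \cite[IX.4.7]{SGA7}. As in \cite{AVAVojta}, level structures are not required to be symplectic. The fine moduli scheme $\cA_g^{[m]}$ is defined over $\QQ$. Its minimal compactification carries an ample $\QQ$-line bundle $\lambda$, whose degree on $C$ is the height of the corresponding family \cite[V.2.5]{FC}.

\subsection{Period matrices near a point}\label{ss:local}

Let $P$ be a family of dimension $n$, and let $t$ be a local coordinate at a point $v\in C$. Let $\Lambda$ be the period lattice of a nearby fiber, put $V=\Lambda\otimes\QQ$, and let $W\subset V$ be the space of vanishing cycles. It is isotropic, its dimension $r=r_v$ is the toric rank at $v$, and $W^\perp$ is the space of invariant cycles.

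A symplectic basis identifies $V$ with the set of pairs $(a,b)\in\QQ^n\times\QQ^n$, and $\Lie P_t$ with $\CC^n$, in such a way that $(a,b)$ has period $\tau(t)a+b$. Call the basis \defi{adapted} if $W=0\times(\QQ^r\times0)$. In an adapted basis, the nilpotent orbit theorem \cite{Schmid} gives
\begin{equation}\label{eq:tau}
\tau(t)=\frac{\log t}{2\pi i}\,B+\tau_0(t),\qquad B=\begin{pmatrix}B_0&0\\0&0\end{pmatrix}.
\end{equation}
Here $\tau_0$ is holomorphic at $0$, the rational $r\times r$ matrix $B_0$ is positive definite, and the lower right block $\tau''$ of size $n-r$ has $\im\tau''(0)>0$. The coordinates on $\CC^n$ form a frame of $\omega_P$ at $v$, in which the Kodaira--Spencer map is $d\tau$, up to a constant. For a family of level $m$ we always take a basis of $\Lambda$, and then $B\equiv0\pmod m$. The same description holds over a polydisc minus the divisor $t=0$, with $\tau_0$ holomorphic on the polydisc.

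Let $J=\CC^{n-r}$, with the Hermitian metric $(\im\tau''(0))^{-1}$. This is the Lie algebra of the abelian part of the fiber at $v$. Evaluating the last $n-r$ coordinates of $\tau(t)a+b$ at $t=0$ gives a map
\[
p\colon V_\RR\to J,
\]
which induces a symplectic isomorphism $(W^\perp/W)_\RR\simeq J$. We give $(V/W^\perp)_\RR$ the Euclidean metric $|(a,b)|^2=B[a]/2\pi$. These constructions are functorial: an isogeny, or the inclusion of a subfamily, induces isometric embeddings of both spaces, and the map on $J$ is complex linear and compatible with $p$.

\subsection{Curves on varieties not of general type}

\begin{lemma}\label{lem:curves}
Let $X$ be a smooth projective variety of dimension $n>0$ that is not of general type. Let $D$ be a reduced divisor, $M$ a big $\QQ$-divisor, and $\epsilon>0$. Then there is a morphism $f\colon C\to X$ from a smooth connected projective curve such that $f(C)\not\subset D$, the divisor $f^*D$ is reduced, $\deg f^*M>0$, and
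\[
\mu_{\max}(f^*\Omega_X)\leq\epsilon\deg f^*M .
\]
\end{lemma}

\begin{proof}
Write $M$ as the sum of an ample and an effective $\QQ$-divisor. After adding the support of the latter to $D$, we may assume that $M$ is ample. If $X$ is uniruled, a general free rational curve has the required properties \cite[II.3]{KolRC}.

Otherwise $K_X$ is pseudo-effective \cite{BDPP}. For rational $\delta>0$ the big divisor $K_X+\delta M$ has an ample model $X\dashrightarrow X_\delta$, which is a birational contraction \cite[Corollary~1.1.1]{BCHM}. Its image $H$ on $X_\delta$ is ample, and $H^n=\vol(K_X+\delta M)$ tends to $0$ with $\delta$. Outside a closed subset of codimension at least two, $X_\delta$ is an open subset of $X$. Hence a general complete intersection curve $C$ of large multiples of $H$ lies in $X$ and is transverse to $D$.

Since $X_\delta$ is normal and not uniruled, {\sc Miyaoka}'s theorem \cite[Corollary~8.6]{Miyaoka} says that $\Omega_X|_C$ is nef. Therefore
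\[
\mu_{\max}(\Omega_X|_C)\leq K_X\cdot C\leq H\cdot C\leq (H^n/M^n)^{1/n}\,(M\cdot C),
\]
where the last step is the Khovanskii--Teissier inequality on a common resolution. Now take $\delta$ small.
\end{proof}

\section{A height inequality with absolute constants}
\addtocontents{toc}{\protect\noindent\hspace{0.26in}Toric ranks and ranks of collisions are small compared to the height.\protect\par}

\subsection{Admissible subspaces}

In the notation of \S\ref{ss:local}, call a $\QQ$-subspace $\Delta\subsetneq V$ \defi{admissible} at $v$ if it contains $W$, and if
\[
p(\Delta_\RR)=p\big((\Delta\cap W^\perp)_\RR\big)
\]
and this is a complex subspace of $J$. Let $c$ be the complex codimension of $p(\Delta_\RR)$, and put $k=\frac12\dim V/\Delta$, so that $c\leq k$. In the exact sequence
\begin{equation}\label{eq:graded}
0\to J/p(\Delta_\RR)\to (V/\Delta)_\RR\to \big(V/(\Delta+W^\perp)\big)_\RR\to0
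\end{equation}
the outer terms carry quotient metrics, so the middle term has a Haar measure. Let $\vol(\Delta)$ be the covolume of the image of $\Lambda$ for this measure. At a point of good reduction, an admissible subspace is the same as a proper abelian subvariety $P'\subset P_v$, and $\vol(\Delta)=\chi(P_v)/\chi(P')$.

\begin{proposition}\label{prop:height}
Let $P$ be a family of dimension $n>0$ over $C$. Suppose that an admissible subspace $\Delta_v$ is given at each of finitely many points $v$. Then
\[
\frac1e\sum_v k_v\vol(\Delta_v)^{1/k_v}\ \leq\ 2\sigma(P)\Big(h(P)+\sum_v c_v\Big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.} Fix one of the points $v$. We have $\Delta^\perp\subset W^\perp$ and $\Delta^\perp+W=(\Delta\cap W^\perp)^\perp$. So a complement $V_2$ of $\Delta^\perp\cap W$ in $\Delta^\perp$ is symplectic of dimension $2c$, and $p$ maps $(V_2)_\RR$ onto the orthogonal complement of $p(\Delta_\RR)$. Put $V_1=V_2^\perp$. Then $\Delta\subset V_1$, and $V_1\cap W^\perp=\Delta\cap W^\perp$ for reasons of dimension.

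Choose an adapted basis compatible with $V=V_1\oplus V_2$, and split vectors and matrices into blocks of sizes $n-c$ and $c$; thus $z=(z_1,z_2)$. The blocks $\tau_{21}$ and $\tau_{22}$ are holomorphic at $0$. The space $\Delta$ contains all vectors with $a=0$ and $b_2=0$, so $p(\Delta_\RR)$ is the subspace $z_2=0$. Consequently
\begin{equation}\label{eq:Delta}
a_2=b_2=0\quad\text{and}\quad\tau_{21}(0)\,a_1=0\qquad\text{for all }(a,b)\in\Delta.
\end{equation}
Cover $C$ by finitely many discs with adapted bases, using the bases just constructed at the given points. Below, $N$ tends to infinity through sufficiently divisible integers. In particular $Na\cdot b'\in2\ZZ$ for all $(a,b),(a',b')\in\Lambda$, on every disc.

\smallskip
\emph{Step 2: a bundle of theta functions.} Let $\cL_N$ be the pullback of the Poincar\'e bundle along the graph of the polarization $\frac N2L$. It is rigidified along the origin and has class $NL$. On each disc, its sections on a smooth fiber are the series
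\begin{equation}\label{eq:theta}
s(z)=\sum_{x\in\QQ^n}\gamma(x)\,\ee\big(\tfrac N2\tau[x]+Nx\cdot z\big),\qquad
\gamma(x+a)=\ee(Nx\cdot b)\,\gamma(x)\ \text{ for }(a,b)\in\Lambda .
\end{equation}
Let $\Lambda_a$ be the projection of $\Lambda$ to the first factor, and $\Lambda_b$ its intersection with the second. The functions $\gamma$ are supported on $N^{-1}\Lambda_b^\vee$. Taking one of them on each coset $\xi$ of $\Lambda_a$, independent of $t$, gives a basis $(\vartheta_\xi)$ with $R=N^n\chi(P)$ elements.

Monodromy multiplies $\vartheta_\xi$ by $\ee(\frac N2B[x])$, which does not depend on $x\in\xi$ because $B\Lambda_a\subset\Lambda_b$. So there is an $\epsilon_\xi\in[0,1)$ for which $t^{\epsilon_\xi}\vartheta_\xi$ is single-valued, and this function is holomorphic in $(t,z)$. Extend the direct image of $\cL_N$ to a vector bundle $\cV$ on $C$ by declaring these sections to be a frame.

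In the natural $L^2$-metric the $\vartheta_\xi$ are orthogonal, and a Gaussian integral shows that $\|\vartheta_\xi\|^2$ is a constant times $(\det\im\tau)^{-1/2}$. The coordinate frame of $\det\omega_P$ has squared norm a constant times $\det\im\tau$. Hence the metric on $(\det\cV)^{2}\otimes(\det\omega_P)^{R}$ is flat, and at a degenerate fiber a local generator has norm a constant times $|t|^{2\sum\epsilon_\xi}$. It follows that $2\deg\cV+R\,h(P)$ is $-2$ times the sum of all the $\epsilon_\xi$, so
\begin{equation}\label{eq:degV}
\deg\cV/R=O(1).
\end{equation}

\smallskip
\emph{Step 3: local conditions.} Fix one of the given points $v$ and a real number $\kappa>0$. Write $\ord$ for the order of vanishing along $t=z_2=0$. We claim that the sections of $\cV$ with $\ord s\geq\kappa N$ form a subsheaf of colength at most
\begin{equation}\label{eq:colength}
NR\left(\frac{\kappa^{k+1}}{\Gamma(k+2)\vol(\Delta)}+o(1)\right).
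\end{equation}
A local section is a series \eqref{eq:theta} with coefficients $\gamma(x,t)$. Collecting the terms with the same $x_1$ gives
\[
s=\sum_{x_1}\ee\big(\tfrac N2\tau_{11}[x_1]+Nx_1\cdot z_1\big)\,s_{x_1}(t,z_2),
\]
where
\[
s_{x_1}(t,z_2)=\sum_{x_2}\gamma(x_1,x_2,t)\,\ee\big(\tfrac N2\tau_{22}[x_2]+Nx_2\cdot(z_2+\tau_{21}x_1)\big).
\]
The exponential in front of $s_{x_1}$ is $t^{NB[x_1]/2}$ times a unit. The function $s_{x_1}$ is $t^\epsilon$ times a holomorphic function, with $\epsilon\in[0,1)$ determined by $x_1$.

Let $\Lambda_0$ be the group of all $a_1$ with $(a,b)\in\Lambda\cap\Delta$. By \eqref{eq:Delta} and \eqref{eq:theta}, replacing $x_1$ by $x_1+a_1$ multiplies $s_{x_1}$ by a constant and translates $z_2$ by a multiple of $t$. So $\ord s_{x_1}$ depends only on the class of $x_1$ modulo $\Lambda_0$.

Let $\bar x_1$ be the image of $x_1$ in $\RR^{n-c}/(\Lambda_0)_\RR$. This space is the last term of \eqref{eq:graded} and has dimension $2k-2c$. By the definition of its metric, $B[x_1]/2\geq\pi|\bar x_1|^2$. It therefore suffices to require
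\[
\ord s_{x_1}\geq N(\kappa-\pi|\bar x_1|^2)
\]
for one $x_1$ in each class modulo $\Lambda_0$. This is no condition if $\pi|\bar x_1|^2\geq\kappa$. Otherwise, counting monomials in the $c+1$ variables $(t,z_2)$, it amounts to at most
\[
N^{c+1}(\kappa-\pi|\bar x_1|^2)^{c+1}/(c+1)!+O(N^c)
\]
linear conditions.

The vector $Nx_1$ runs over the dual lattice of $\Lambda_b\cap\Delta$. For compatible Haar measures, the product of the covolumes of $\Lambda_b\cap\Delta$ and $\Lambda_0$ is the covolume of $\Lambda\cap\Delta$, namely $\chi(P)/\vol(\Delta)$. Thus the classes modulo $\Lambda_0$ are distributed over the $\bar x_1$-space with asymptotic density $N^{n-c}\chi(P)/\vol(\Delta)$. Our claim \eqref{eq:colength} follows from the formula
\[
\int_{y\in\RR^{2k-2c},\ \pi|y|^2<\kappa}\frac{(\kappa-\pi|y|^2)^{c+1}}{(c+1)!}\,dy=\frac{\kappa^{k+1}}{\Gamma(k+2)} .
\]

Now take $\kappa_v=e^{-1}(k_v+1)\vol(\Delta_v)^{1/k_v}$. Since $\Gamma(k+1)\geq((k+1)/e)^k$, the fraction in \eqref{eq:colength} is at most $\kappa_v/(k_v+1)$. By \eqref{eq:degV} and Riemann--Roch, $\cV$ has a nonzero meromorphic section $s$ with $\ord s\geq\kappa_vN$ at every given $v$, whose only pole is at an auxiliary point and has order at most $N\sum_v\kappa_v/(k_v+1)+o(N)$.

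\smallskip
\emph{Step 4: the leading term.} Let $E\supset\omega_P$ be the bundle obtained by replacing the frame $(z_1,z_2)$ with $(z_1,z_2/t)$ at each given point. It is nef, because it contains a nef subsheaf of the same rank, and $\deg E=h(P)+\sum c_v$. Let $E_i$ be the graded pieces of its Harder--Narasimhan filtration, and $\mu_i\geq0$ their slopes. Fix a rational $\eta>0$, and give linear coordinates lifting $E_i$ the weight $\mu_i+\eta$. This filters the symmetric algebra of $E$ by subbundles.

Let $w$ be the weight of the Taylor expansion of $s$ at the origin of a general fiber. As all weights are positive, the leading term of this expansion does not depend on how we extend the rigidification to a local trivialization of $\cL_N$. It is therefore a nonzero meromorphic section of
\[
\bigoplus_{\sum j_i(\mu_i+\eta)=w}\ \bigotimes_i\Sym^{j_i}E_i ,
\]
a bundle with $\mu_{\max}\leq w$. Its pole is no worse than that of $s$. At $v$ it vanishes to order at least $\kappa_vN$, since every coefficient of $s$ as a series in $(z_1,z_2/t)$ does. Comparing degrees, and applying Lemma~\ref{lem:zero} to a very general fiber, we obtain
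\[
N\sum_v\frac{k_v}{k_v+1}\,\kappa_v-o(N)\ \leq\ w\ \leq\ 2\sigma(P)\,N\,(\deg E+n\eta).
\]
Divide by $N$, and let $N\to\infty$ and $\eta\to0$.
\end{proof}

\subsection{Degenerate fibers}

\begin{lemma}\label{lem:toric}
A family $A$ of level $m$ satisfies $\ \sum_v r_v\leq 8\pi e\,h(A)/m$.
\end{lemma}

\begin{proof}
At each point with $r_v>0$ take $\Delta_v=W^\perp$. Then $c_v=0$ and $k_v=r_v/2$, and
$\vol(\Delta_v)=\det(B_0/2\pi)^{1/2}\geq(m/2\pi)^{k_v}$. Apply Proposition~\ref{prop:height}, with $\sigma(A)\leq1$.
\end{proof}

\subsection{Collisions}

Let $A$ and $A'$ be families of level $m$ and dimension $g$ over $C$, with period lattices $H$ and $H'$. The level structures give an isomorphism $\iota\colon A[m]\to A'[m]$, and we assume that $\iota$ respects the Weil pairings.

We say that $A$ and $A'$ \defi{collide} at $v$ if $H$ and $H'$ have adapted bases at $v$ with the following properties:
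\begin{itemize}
\item the two bases correspond modulo $m$ under $\iota$;
\item the period matrices $\tau$ and $\tau'$ have the same matrix $B$ in \eqref{eq:tau}, of rank $r$;
\item the last $g-r$ rows of $\tau-\tau'$ vanish at $v$.
\end{itemize}
We then use these bases to identify $H'$ with $H$ near $v$. Write $W_A$, $J_A$ and $p_A$ for the objects of \S\ref{ss:local}; they are the same for both families. The Hodge structures are given by the Lagrangian subspaces
\[
F_t=\{(a,-\tau(t)a):a\in\CC^g\},\qquad F'_t=\{(a,-\tau'(t)a):a\in\CC^g\}
\]
of $H_\CC$. Their intersections with $W_A^\perp$ do not depend on the branch of $\log t$.

\begin{proposition}\label{prop:collisions}
Suppose that $m>4e$ and that $A$ and $A'$ collide at each point $v$ of a finite set. Then there are subspaces $W_A\subset U_v\subset H_\QQ$ such that
\[
F_t\cap U_v^\perp=F'_t\cap U_v^\perp\quad\text{in $H_\CC$, for all $t\neq0$ near $v$,}
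\]
and
\[
\sum_v\dim (U_v/W_A)\leq\frac{8e}{m-4e}\,\big(h(A)+h(A')\big).
\]
\end{proposition}

We first construct the family to which Proposition~\ref{prop:height} will be applied. Let $Q$ be the quotient of $A\times A'$ by the graph of $\iota$, so that $\Lie Q=\Lie A\oplus\Lie A'$.

\begin{lemma}\label{lem:P}
There is a subfamily $P\subset Q$ with $\sigma(P)\leq1/m$, such that $\Lie P$ surjects onto both $\Lie A$ and $\Lie A'$ on the smooth fibers.
\end{lemma}

\begin{proof}
We use the argument behind the canonical filtration of {\sc Stuhler} and {\sc Grayson} \cite{Grayson}. Work in a very general fiber. For an abelian subvariety $P$ of $Q$ put $\Phi(P)=m^{\dim P}\chi(P)$. This is the covolume of its period lattice after the Hermitian form has been multiplied by $m$. In particular $\Phi(Q)=1$. The form
\[
\psi\big((x,x'),(y,y')\big)=m\big(\langle x,y\rangle-\langle x',y'\rangle\big)
\]
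is integral on the period lattice of $Q$, because $\iota$ respects the Weil pairings. Since $\Phi(Q)=1$, it identifies this lattice isometrically with its dual. The $\psi$-orthogonal $P^\psi$ of an abelian subvariety is again an abelian subvariety, and self-duality gives $\Phi(P^\psi)=\Phi(P)$.

Covolumes of sublattices satisfy
\[
\Phi(P_1+P_2)\,\Phi\big((P_1\cap P_2)^0\big)\leq\Phi(P_1)\,\Phi(P_2),
\]
and the values of $\Phi$ are rational with bounded denominators. So $\Phi$ has a minimizer $P$ that contains all other minimizers. Monodromy permutes the abelian subvarieties of a very general fiber and preserves $\Phi$. Hence it preserves $P$, which thus extends to a subfamily.

Since $P^\psi$ is also a minimizer, we have $P^\psi\subset P$. Thus $P\neq0$, and minimality gives $\sigma(P)\leq1/m$. Moreover $\psi$ vanishes on $\Lie P^\psi$. The intersection of $\Lie P^\psi$ with either summand of $\Lie Q$ is then a complex subspace on which $\langle\ ,\ \rangle$ vanishes, so it is zero. By duality both projections of $\Lie P$ are surjective. This is a property of the period lattices, so it holds on every smooth fiber.
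\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collisions}]
Take $P$ as in Lemma~\ref{lem:P}, fix a collision point $v$, and let $\Lambda$, $V$, $W$, $J$, $p$ refer to $P$. Near $v$, the period lattice of $Q$ consists of the pairs $(x,x')\in(\frac1mH)^2$ with $x-x'\in H$. So we have a homomorphism
\[
\delta\colon\Lambda\to H,\qquad\delta(x,x')=x-x',
\]
which commutes with the local monodromy. Set $U_v=W_A+\delta(V)$.

Given $y'\in F'_t$, surjectivity of the projection onto $A'$ provides $y\in F_t$ with $(y,y')\in V_\CC$. For $x\in F_t\cap U_v^\perp$ we get $\langle x,y'\rangle=\langle x,y\rangle=0$. As $F'_t$ is Lagrangian, $x\in F'_t$. By symmetry, $F_t\cap U_v^\perp=F'_t\cap U_v^\perp$.

For the estimate we may assume $U_v\neq W_A$. Let $\Delta=\delta^{-1}(W_A)\subsetneq V$; it contains $W$. Let $\ell\colon J\to J_A$ be the isometric embedding $J\subset J_A\oplus J_A$ followed by the difference map. It is complex linear and $\ell\circ p=p_A\circ\delta$. Since $p$ and $p_A$ are bijective on $(W^\perp/W)_\RR$ and $(W_A^\perp/W_A)_\RR$, we find
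\[
p(\Delta_\RR)\subset\ker\ell=p\big((\Delta\cap W^\perp)_\RR\big).
\]
So $\Delta$ is admissible, with $2k=\dim(U_v/W_A)$.

We claim that $\vol(\Delta)\geq2^{-k}$. The map $\delta$ sends the two outer terms of \eqref{eq:graded} to $J_A$ and to $(H_\QQ/W_A^\perp)_\RR$, and both maps have norm at most $\sqrt2$. The first is injective. To see that the second is injective, suppose that $x\in V_\RR$ has $\delta x\in (W_A^\perp)_\RR$, and choose $x_0\in W^\perp_\RR$ with $p(x_0)=p(x)$. Then $p_A\delta(x-x_0)=0$, so $x-x_0\in\Delta_\RR$.

Let $I$ be the image of $\Lambda$ in $H_\QQ/W_A$. It follows that $2^k\vol(\Delta)$ is at least the product of the covolumes of $I\cap J_A$ and of the image of $I$ in $H_\QQ/W_A^\perp$, each taken in its real span. The first of these is a lattice in the complex space $\ell(J)$ on which the symplectic form is integral, so its covolume is at least $1$. The Gram matrix of the second is $m/2\pi$ times a positive definite integer matrix, so its covolume is also at least $1$. This proves the claim.

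Finally, $h(P)\leq h(A)+h(A')$ and $c_v\leq k_v$, so Proposition~\ref{prop:height} gives
\[
\frac1{2e}\sum_v k_v\leq\frac2m\Big(h(A)+h(A')+\sum_v k_v\Big).
\]
Solving for $\sum 2k_v$ completes the proof.
\end{proof}

\section{Proof of the main results}
\addtocontents{toc}{\protect\noindent\hspace{0.26in}We count poles of the Kodaira--Spencer map and deduce Theorems A and B.\protect\par}

\subsection{The Kodaira--Spencer map on a branched cover}

Let $X$ be a smooth projective variety, $D\subset X$ a reduced divisor, and $X'\to X\smallsetminus D$ a finite \'etale cover of degree $d$, equipped with a morphism to $\cA_g^{[m]}$. Let $f\colon C\to X$ be a morphism from a smooth connected projective curve, with $f(C)\not\subset D$ and $f^*D$ reduced. The pullback of $X'$ extends to a finite cover $\varpi\colon C'\to C$ with $C'$ smooth. Each component of $C'$ carries a family $A$ of level $m$. Let $h$ be the sum of their heights.

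\begin{proposition}\label{prop:KS}
If $m\geq160\,d$, then $h\leq40\,gd\,\mu$, where $\mu=\max\{0,\mu_{\max}(f^*\Omega_X)\}$.
\end{proposition}

\begin{proof}
The argument applies to each component of $C'$ separately, with its own degree in place of $d$, so we treat a connected $C'$. The Kodaira--Spencer map of the abelian scheme over $X'$ pulls back to a meromorphic map
\[
\theta\colon\omega_A\dashrightarrow\omega_A^\vee\otimes\varpi^*f^*\Omega_X .
\]
Let $\omega'\subset\omega_A$ be the subsheaf of sections with regular image, and let $\rho=\sum_{x\in C'}\rho_x$ be its colength. The kernel of $\theta|_{\omega'}$ is killed by the Kodaira--Spencer map over $C'$, so it has degree at most $0$. Since $\omega_A$ is nef, the image has degree at most $gd\mu$. Thus
\begin{equation}\label{eq:arakelov}
h-\rho\leq gd\mu .
\end{equation}

Only points $x$ over $D$ contribute to $\rho$. Near the image of such a point, choose coordinates $(u,y)$ on $X$ in which $D$ is $u=0$ and the branch of $C$ is $y=0$. The branch of $X'$ through $x$ is given by $u=t^\nu$, where $\nu=\nu_x\leq d$. By \eqref{eq:tau}, the derivatives of $\tau$ with respect to $y$ are holomorphic. So a section $a(t)$ of $\omega_A$ lies in $\omega'$ if and only if
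\begin{equation}\label{eq:regular}
\frac{d\tau}{dt}\,a\equiv0\pmod{t^{\nu-1}} .
\end{equation}
In particular $t^\nu\omega_A\subset\omega'$ at $x$.

Let $C''$ be the normalization of the union of the components of $C'\times_CC'$ other than the diagonal. Each projection $C''\to C'$ has degree $d-1$, so the two pullbacks of $A$ have total height $2(d-1)h$. The Weil pairing of the level structure is constant on $C'$, so their level structures are compatible. For each $\nu$-th root of unity $\zeta\neq1$, the branch $t\mapsto(t,\zeta t)$ defines a point of $C''$. There the two families have period matrices $\tau(t)$ and $\tau(\zeta t)$, and they collide.

Applying Proposition~\ref{prop:collisions} on each component of $C''$, we obtain subspaces $U_{x,\zeta}\supset W_A$ with
\[
F_t\cap U_{x,\zeta}^\perp=F_{\zeta t}\cap U_{x,\zeta}^\perp
\qquad\text{and}\qquad
\sum_{x,\zeta}\dim(U_{x,\zeta}/W_A)\leq\frac{16e(d-1)}{m-4e}\,h .
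\]
Put $U_{x,1}=W_A$, and fix a primitive $\nu$-th root of unity $\zeta_0$. By averaging over $\zeta$, we can choose $\zeta$ so that $U=U_{x,\zeta}+U_{x,\zeta_0/\zeta}$ satisfies
\[
\nu\dim(U/W_A)\leq2\sum_{\zeta'}\dim(U_{x,\zeta'}/W_A).
\]
For this $U$ we have $F_t\cap U^\perp=F_{\zeta t}\cap U^\perp=F_{\zeta_0t}\cap U^\perp$.

The subspaces $F_t\cap U^\perp$ therefore define a holomorphic map to a Grassmannian that factors through $t^\nu$. They span a subbundle of $F_t\cap W_A^\perp$ of rank at least $g-\dim U$, with a frame of vectors $(a,-\tau a)$ that are holomorphic functions of $t^\nu$. The vectors $a$ are independent at $t=0$, and their first $r_x$ coordinates vanish. They satisfy \eqref{eq:regular}, because
\[
\frac{d\tau}{dt}\,a=\frac{d(\tau a)}{dt}-\tau\,\frac{da}{dt}
\]
and the last term only involves holomorphic columns of $\tau$. Hence
\[
\rho_x\leq\nu\dim U\leq d\,r_x+2\sum_{\zeta}\dim(U_{x,\zeta}/W_A).
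\]
Summing over $x$ and using Lemma~\ref{lem:toric}, we find
\[
\rho\leq\left(\frac{8\pi e\,d}{m}+\frac{32e\,(d-1)}{m-4e}\right)h\leq(8\pi e+32e)\,\frac dm\,h\leq\frac{156}{160}\,h .
\]
Together with \eqref{eq:arakelov}, this gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Let $Z$ be an irreducible subvariety of positive dimension in $\Sym^d\cA_g^{[m]}$. Over a dense open subset of $Z$, the supports of the corresponding cycles form a finite \'etale cover of some degree $d'\leq d$. The induced map to $\Sym^{d'}\cA_g^{[m]}$ has finite fibers.

Choose a smooth projective model $X$ of $Z$ on which this map extends to a morphism to the $d'$-th symmetric power of the minimal compactification. Choose a reduced divisor $D\subset X$ outside which the cover is finite \'etale and maps to $\cA_g^{[m]}$. The external product of $d'$ copies of $\lambda$ descends to an ample $\QQ$-line bundle on the symmetric power, and its pullback $M$ to $X$ is big. For any curve as in Proposition~\ref{prop:KS} we have $h=\deg f^*M$.

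If $X$ were not of general type, Lemma~\ref{lem:curves} with $\epsilon=1/(80gd)$ would give a curve with $h>0$ and $\mu\leq h/(80gd)$. This contradicts Proposition~\ref{prop:KS}. \qed

\subsection{Very large levels}\label{ss:bounding}

We need the following uniformity theorem of {\sc Abramovich} and {\sc Voloch} \cite[Theorem~1.7]{AV}. The fibered power hypothesis made there was proved in \cite{Abr}, and {\sc Bresciani} \cite[proof of Theorem~B]{Bresciani} notes that {\sc Lang}'s conjecture is only needed over the base field.

\begin{theorem}\label{thm:AV}
Assume Conjecture~\ref{conj:Lang}. Let $Z$ be a quasi-projective variety over $\QQ$ whose geometric subvarieties of positive dimension are all of general type. Then, for number fields $K'$, the cardinality of $Z(K')$ is bounded in terms of $Z$ and $[K':\QQ]$.
\end{theorem}

\begin{proposition}\label{prop:bounded}
Assume Conjecture~\ref{conj:Lang}. If a principally polarized abelian variety $A$ of dimension $g$, over a number field $K$ of degree at most $d$, has a full level-$m$ structure, then $m$ is bounded in terms of $g$ and $d$.
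\end{proposition}

\begin{proof}
Either the odd part or the $2$-part of $m$ is a divisor $n_0\geq\sqrt m$ that is prime to some $\ell\in\{2,3\}$. Let $\mathfrak q$ be a prime of $K$ above $\ell$, of norm $q\leq3^d$, and put $n=n_0/\gcd(n_0,q-1)$. It suffices to bound $n$, so assume $n>4q^2$.

The module $A[n_0]$ is unramified at $\mathfrak q$, so $A$ is semistable there \cite[IX.4.7]{SGA7}. Frobenius $\varphi$ satisfies $(\varphi-1)(\varphi-q)=0$ on $A[n_0]$. Hence $(\varphi-1)(\varphi-q)/n_0$ is an endomorphism of the abelian part of the reduction, and also of the lattice $Y$ in the $\mathfrak q$-adic uniformization of $A$. On these two objects the eigenvalues of $\varphi$ have absolute value $\sqrt q$ and $1$ respectively. So all eigenvalues of this endomorphism have absolute value less than $1$, and by integrality they vanish. It follows that the abelian part is zero, and that $\varphi$, which has finite order on $Y$, acts trivially on $Y$.

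Thus $A=T/Y$ over $K_{\mathfrak q}$, with $T$ a split torus. The polarization gives $Y$ a positive definite monodromy form $\beta$ \cite[Chapter~III]{FC}. Let $\beta_0$ be its minimum on $Y\smallsetminus0$.

Write $A[n_0]=G_0\oplus M_0$, with $G_0$ constant and $M_0\simeq\mu_{n_0}^g$. Equivariance under $\varphi$ shows that $q-1$, and hence $n_0/n$, kills the image of $M_0$ in $Y/n_0Y$ and the values of the Weil pairing on $G_0$. Therefore $M=M_0[n]$ equals $T[n]$, the group $G=G_0[n]$ maps isomorphically to $Y/nY$, and both are Lagrangian in $A[n]$. For each integer $a\geq0$ with $1+a^2\leq n$, put
\[
I_a=\{(x,ax):x\in G\}\oplus\{(-ay,y):y\in M\}\subset A^2[n].
\]
This is a Lagrangian subgroup defined over $K$. So $n$ times the product polarization descends to a principal polarization on $A_a=A^2/I_a$.

The uniformizing lattice of $A_a$ at $\mathfrak q$ is $\frac1n\{(x,y)\in Y^2:y\equiv ax\bmod n\}$, with monodromy form $n(\beta\oplus\beta)$. For a nonzero pair $(x,y)$ satisfying this congruence, either $y=ax$, or
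\[
(1+a^2)\big(\beta(x)+\beta(y)\big)\geq\beta(y-ax)\geq n^2\beta_0\geq(1+a^2)^2\beta_0 .
\]
So the minimum of the monodromy form of $A_a$ is $(1+a^2)\beta_0/n$. The polarized varieties $A_a$ are therefore pairwise non-isomorphic over $\overline K$, and there are at least $\sqrt n$ of them.

As $\ell\nmid n$, they all have a full level-$\ell^8$ structure over $K'=K(A[\ell^8])$, a field of degree bounded in terms of $g$ and $d$. Hence $\sqrt n\leq\#\cA_{2g}^{[\ell^8]}(K')$. Since $\ell^8\geq160$, the right hand side is bounded by Theorems~\ref{thm:B} and~\ref{thm:AV}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

If $A$ has a full level-$m$ structure, then so does $A^\vee$, by Cartier duality. By {\sc Zarhin}'s trick, $(A\times A^\vee)^4$ is principally polarized over the same field. An abelian variety over $\overline\QQ$ has finitely many direct factors up to isomorphism \cite[Theorem~18.7]{Milne}. So, after replacing $g$ by $8g$, we need only consider principally polarized varieties.

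By Proposition~\ref{prop:bounded}, only finitely many levels occur. Fix one of them, $m\geq160\,d$, and suppose that $\cA_g^{[m]}$ has infinitely many closed points of some degree $d'\leq d$ over $\QQ$. These give infinitely many rational points of $\Sym^{d'}\cA_g^{[m]}$. Their Zariski closure has a component $Z$ of positive dimension with $Z(\QQ)$ dense. Such a component is geometrically irreducible, and it is of general type by Theorem~\ref{thm:B}. This contradicts Conjecture~\ref{conj:Lang}. \qed

\appendix

\section{Log canonical thresholds on abelian varieties}

Here we prove the estimate used in Lemma~\ref{lem:zero}. It says that every effective $\QQ$-divisor in the class of the $\QQ$-polarization has log canonical threshold at least $1/(2\sigma(P))$.

\begin{proposition}\label{prop:lct}
Let $D$ be an effective ample $\QQ$-divisor on a complex abelian variety $P$, and suppose that $(P,D)$ is not klt. Then there is an abelian subvariety $P'\subsetneq P$ with $\chi(2D|_{P'})\leq\chi(2D)$.
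\end{proposition}

\subsection{}
We use four known facts.
\begin{enumerate}
\item If $(P,D)$ is log canonical and $Z$ is a minimal log canonical center, then $Z$ is normal and $D|_Z\sim_\QQ K_Z+D_Z$ for an effective $\QQ$-divisor $D_Z$. This is {\sc Kawamata}'s subadjunction, in the form of \cite[Theorem~4.1]{FG}.

\item If $(P,D)$ is log canonical, $Z$ is a reduced union of log canonical centers, and $L$ is a line bundle with $L-D$ ample, then $H^0(P,L)\to H^0(Z,L)$ is surjective \cite[Theorem~11.1]{Fujino}.

\item If a smooth projective variety $S$ has a morphism to an abelian variety that is generically finite onto its image, then $h^0(K_S)\geq\chi(S,K_S)$, by generic vanishing \cite{GL} and semicontinuity. If $S$ is a resolution of a subvariety with finite stabilizer, then $\chi(S,K_S)\geq1$ \cite[Theorem~3]{EL}.

\item If $S$ is as in the first part of (3) and $M$ is a big line bundle on $S$, then $H^0(K_S+M)\neq0$.
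\end{enumerate}
We recall the proof of (4). Write $M\sim_\QQ M_1+M_2$ with $M_1$ ample and $M_2$ effective, and push $\mathcal O_S(K_S+M)\otimes\mathcal J(M_2)$ forward to the abelian variety. By {\sc Nadel} vanishing we obtain a nonzero sheaf whose twists by $\mathrm{Pic}^0$ have no higher cohomology. All these twists have the same $h^0$. It cannot be zero, since the Fourier--Mukai transform is an equivalence.

\subsection{}
\begin{proof}[Proof of Proposition~\ref{prop:lct}]
Scaling $D$ down only strengthens the conclusion, so we may assume that $(P,D)$ is log canonical. Let $Z$ be a minimal log canonical center, and let $P'$ be the identity component of its stabilizer. Then $\overline Z=Z/P'$ is a normal subvariety of $P/P'$ with finite stabilizer. Let $P''$ be the orthogonal complement of $P'$ with respect to the class of $D$.

Fix a rational number $x>2$. For a sufficiently divisible integer $j$, the isogeny
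\[
\alpha\colon P'\times P''\to P,\qquad\alpha(u,u'')=j(u+u''),
\]
satisfies $x\alpha^*D\equiv L'\boxtimes L''$, with $L'$ and $L''$ ample line bundles. Let $\phi\colon P''\to P/P'$ be the isogeny induced by $\alpha$. Since $\deg\alpha=j^{2\dim P'}\deg\phi$, we have
\begin{equation}\label{eq:ratio}
\frac{\chi(xD)}{\chi(xD|_{P'})}=\frac{h^0(P'',L'')}{\deg\phi}.
\end{equation}

Put $Z''=\phi^{-1}(\overline Z)$. Then $\alpha^{-1}(Z)=P'\times Z''$ is a union of log canonical centers of $\alpha^*D$. By (2) and the K\"unneth formula, $h^0(P'',L'')\geq h^0(Z'',L'')$. Pulling back (1) and restricting to a general $\{u\}\times Z''$ gives $x^{-1}L''|_{Z''}\equiv K_{Z''}+D''$, with $D''$ effective.

Let $\overline S\to\overline Z$ be a resolution, and let $\varrho\colon S\to Z''$ be its \'etale pullback. For a suitable effective $\varrho$-exceptional divisor $E$, the class $x^{-1}\varrho^*L''-K_S+E$ is that of an effective $\QQ$-divisor. Because $x>2$, the line bundle
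\[
M=\varrho^*L''-2K_S+2E
\]
is big on every component of $S$. By (4), $K_S+M=\varrho^*L''+2E-K_S$ has a section that is nonzero on every component. Multiplication by this section, the normality of $Z''$, and (3) now give
\[
h^0(Z'',L'')=h^0(S,\varrho^*L''+2E)\geq h^0(K_S)\geq\chi(S,K_S)=\deg\phi\cdot\chi(\overline S,K_{\overline S})\geq\deg\phi .
\]
So the ratio \eqref{eq:ratio} is at least $1$ for every rational $x>2$, and hence also for $x=2$.
\end{proof}

\end{document}
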